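# Global well-posedness and scattering for the 5D defocusing conformal NLW with nonradial data in a critical Besov space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $\partial_t^2u-\Delta u+|u|u=0$ on $\mathbb R^{1+5}$ is globally well-posed and scatters for all data in the critical space $\dot B^{9/8}_{8/5,2}\times\dot B^{1/8}_{8/5,2}$, with a spacetime bound depending only on the norm of the data. This removes the radial hypothesis from a theorem of Miao, Yang and Zhao and enlarges their space $\dot B^3_{1,1}\times\dot B^2_{1,1}$. The proof combines time-weighted Strichartz estimates, an interaction Morawetz inequality on null hyperplanes, and the conformal inversion.

## 1. Introduction

We study real-valued solutions of
$$
\partial_t^2u-\Delta u+|u|u=0\quad\text{on }\mathbb R\times\mathbb R^5,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).\tag{1.1}
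$$
The dilation $u\mapsto\lambda^2u(\lambda t,\lambda x)$ preserves the equation and the norm of the data in $\mathcal H=\dot H^{1/2}\times\dot H^{-1/2}$. The conserved energy
$$
E(u(t))=\int_{\mathbb R^5}\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac13|u|^3\Big)dx
$$
lies half a derivative above $\mathcal H$ and does not control the critical norm. Lindblad and Sogge [15] showed that (1.1) is locally well-posed in $\mathcal H$ and that small data scatter. All data in $\mathcal H$ are conjectured to scatter.

For large nonradial data, scattering is known in weighted energy spaces; see Ginibre–Velo [11], Yang [19] and Shen [17]. The first unconditional large data result in a scale-invariant space is due to Dodson [4], who treated the cubic equation in $\mathbb R^3$ with radial data in $\dot B^2_{1,1}\times\dot B^1_{1,1}$. Miao, Yang and Zhao [16] proved the corresponding theorem for (1.1), with radial data in $\dot B^3_{1,1}\times\dot B^2_{1,1}$. Dodson then treated radial Besov data in other dimensions [8], and reached all radial data in $\mathcal H$ for $d=3$ in [5] and for $d\ge4$ in [9]. These proofs depend on radial Sobolev or radial Strichartz inequalities. Without symmetry, Dodson [7] obtained scattering in $L^1$-based critical Besov spaces for the superconformal powers $3<p<5$ in $\mathbb R^3$.

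Let $S(t)(u_0,u_1)$ be the free wave with data $(u_0,u_1)$, and put $\vec S=(S,\partial_tS)$. The critical spaces
$$
\mathcal B_r=\dot B^{5/r-2}_{r,2}\times\dot B^{5/r-3}_{r,2}(\mathbb R^5),\qquad 1\le r\le2,
$$
increase with $r$, and $\mathcal B_2=\mathcal H$. We write
$$
\mathcal B=\mathcal B_{8/5}=\dot B^{9/8}_{8/5,2}\times\dot B^{1/8}_{8/5,2}.
$$

**Theorem 1.** *For every $(u_0,u_1)\in\mathcal B$, the solution $u$ of (1.1) is global, and there are $(u_0^\pm,u_1^\pm)\in\mathcal H$ such that*
$$
\lim_{t\to\pm\infty}\big\|(u(t),\partial_tu(t))-\vec S(t)(u_0^\pm,u_1^\pm)\big\|_{\mathcal H}=0.\tag{1.2}
$$
*Moreover, there is a nondecreasing function $A:[0,\infty)\to[0,\infty)$ such that*
$$
\|u\|_{L^3_{t,x}(\mathbb R\times\mathbb R^5)}\le A\big(\|(u_0,u_1)\|_{\mathcal B}\big).\tag{1.3}
$$

**Remark 1.1.**

1. Since $\dot B^3_{1,1}\times\dot B^2_{1,1}\subset\mathcal B$, the main theorem of [16] holds without any symmetry. Theorem 1 also covers the Sobolev spaces $\dot W^{5/r-2,r}\times\dot W^{5/r-3,r}$ for $1<r\le8/5$.

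2. The data need not have locally finite energy, and they may concentrate at infinitely many points. For example, one may take $u_0=\sum_kc_k\lambda_k^2\varphi(\lambda_k(x-x_k))$ with $\varphi\in C_c^\infty$, $(c_k)\in\ell^1$, and arbitrary scales $\lambda_k$ and centers $x_k$.

3. The full conjecture is the case $r=2$, and we do not prove it. For radial data it is known by [9]. The exponent $8/5$ is the endpoint for our method. Indeed, a wave packet of frequency $2^j$ and amplitude one on a $2^{-j}\times(2^{-j/2})^4$ plate keeps its shape for unit time. Its $L^4_x$ norm is about $2^{-3j/4}$ and its $\mathcal B_r$ norm is about $2^{(2/r-2)j}$. So the analogue of the linear estimate (3.1) fails for $r>8/5$.

The main work is the following statement about a single solution.

**Proposition 1.2.** *If $(u_0,u_1)\in\mathcal B$, then the solution of (1.1) exists on $[0,\infty)$ and belongs to $L^3([0,\infty)\times\mathbb R^5)$.*

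Its proof has three steps.

1. Following the splitting method of [14, 10, 9], we write $u=f+z$, where $f$ is a small solution and $z$ has smooth compactly supported data. We show that $|f|f\in L^1_t\dot B^{1/8}_{8/5,2}$. As a result, $f$ inherits the bound $t^{1/2}f\in L^4_{t,x}$ from the free wave.

2. We bound the $L^4_{t,x}$ norm of a large forced solution *linearly* by $E^{1/2}$ and the $L^1_tL^2_x$ norm of the force. Here we use the analogy, familiar from light-front physics, between the wave equation in null coordinates and a Schrödinger equation in one dimension fewer. It lets us run the interaction Morawetz argument of Colliander–Keel–Staffilani–Takaoka–Tao [3], in the higher-dimensional form of [18]. A different, equal-time interaction functional for waves appears in [6].

3. The norm $\|t^{1/2}f\|_{L^4_{t,x}}$ is invariant under the conformal inversion. After inverting, step 2 shows that the energy of $z$ grows slowly enough to be integrable in time.

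Section 2 collects standard tools, and Section 3 constructs the decomposition. In Section 4 we deduce Theorem 1 from Proposition 1.2 by a profile decomposition, as is done in [4, 16]. Section 5 proves Proposition 1.2.

We write $\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$, $F(u)=|u|u$, and
$$
\Box^{-1}G(t)=\int_0^tS(t-t')(0,G(t'))\,dt'.
$$
The notation $X\lesssim Y$ means $X\le CY$. We often use
$$
|F(a)-F(b)|\le(|a|+|b|)|a-b|,\qquad |F(a+b)-F(a)-F(b)|\le2|a||b|.\tag{1.4}
$$

## 2. Basic tools

### 2.1. Harmonic analysis

Let $P_j$ and $P_{\le j}$ be the usual Littlewood–Paley projections. The symbol of $P_{\le j}$ equals one for $|\xi|\le2^j$ and vanishes for $|\xi|\ge2^{j+1}$, and $P_j=P_{\le j}-P_{\le j-1}$. The norm of $\dot B^s_{r,q}$ is the $\ell^q_j$ norm of $2^{js}\|P_j\psi\|_{L^r}$; see [1] for the standard properties of these spaces. Bernstein's inequality and the square function estimate give
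$$
\mathcal B\subset\mathcal H,\qquad \dot B^{5/8}_{8/3,2}\subset\dot B^0_{4,2}\subset L^4.\tag{2.1}
$$
Also, $C_c^\infty\times C_c^\infty$ is dense in $\mathcal B$.

**Lemma 2.1.** $\|F(\psi)\|_{\dot B^{1/8}_{8/5,2}}\lesssim\|\psi\|_{L^4}\|\psi\|_{\dot B^{1/8}_{8/3,2}}$.

*Proof.* Put $\delta_h\psi=\psi(\cdot+h)-\psi$. For $0<s<1$,
$$
\|\psi\|^2_{\dot B^s_{r,2}}\sim\int_{\mathbb R^5}|h|^{-2s-5}\|\delta_h\psi\|_{L^r}^2\,dh.
$$
By (1.4) and Hölder's inequality, $\|\delta_hF(\psi)\|_{L^{8/5}}\le2\|\psi\|_{L^4}\|\delta_h\psi\|_{L^{8/3}}$. ∎

### 2.2. The wave equation

Set $U(t)=e^{it|\nabla|}(P_{-1}+P_0+P_1)$. We recall the dispersive and Strichartz estimates [12, 13, 15]:
$$
\|U(t)\psi\|_{L^{r'}}\lesssim(1+|t|)^{-2(2/r-1)}\|\psi\|_{L^r},\qquad1\le r\le2,\tag{2.2}
$$
$$
\|e^{it|\nabla|}\psi\|_{L^q_tL^r_x}\lesssim\|\psi\|_{\dot H^{5/2-1/q-5/r}},\qquad q\ge2,\quad 2\le r<\infty,\quad\frac1q+\frac2r\le1.\tag{2.3}
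$$
On any time interval containing $0$ we also have
$$
\|v\|_{L^3_{t,x}}+\|(v,\partial_tv)\|_{L^\infty_t\mathcal H}\lesssim\|(v,\partial_tv)(0)\|_{\mathcal H}+\|\Box v\|_{L^{3/2}_{t,x}},\tag{2.4}
$$
$$
\|v\|_{L^4_{t,x}}+\|\partial v\|_{L^\infty_tL^2_x}\lesssim\|\partial v(0)\|_{L^2}+\|\Box v\|_{L^1_tL^2_x}.\tag{2.5}
$$

It is convenient to state the local theory for the integral equation
$$
u=w-\Box^{-1}F(u),\tag{2.6}
$$
where $w\in L^3([0,\infty)\times\mathbb R^5)$ is arbitrary.

**Lemma 2.2.**

(a) *Equation (2.6) has a unique maximal solution, on an interval $[0,T_+)$, that lies in $L^3_{t,x}$ on compact subintervals. If $u\in L^3([0,T_+)\times\mathbb R^5)$, then $T_+=\infty$. If $\|w\|_{L^3}$ is small enough, then $\|u\|_{L^3}\le2\|w\|_{L^3}$.*

(b) *For each $K$ there is $\varepsilon(K)>0$ with the following property. If $\|v\|_{L^3}\le K$ and $\|v-w+\Box^{-1}F(v)\|_{L^3}\le\varepsilon(K)$ on $[0,\infty)\times\mathbb R^5$, then $T_+=\infty$ and $\|u\|_{L^3}\le K+1$.*

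*Proof.* By (1.4) and (2.4),
$$
\|\Box^{-1}(F(u)-F(v))\|_{L^3}\le C\big\|(|u|+|v|)(u-v)\big\|_{L^{3/2}}.\tag{2.7}
$$
Part (a) follows by the usual contraction argument.

For (b), divide $[0,\infty)$ into $O(1+K^3)$ intervals $[t_k,t_{k+1})$ on which $\|v\|_{L^3}\le1/(4C)$. Let $d(t)=\|u-v\|_{L^3([0,t]\times\mathbb R^5)}$. For $t\in[t_k,t_{k+1})$ with $t<T_+$, (2.7) gives
$$
d(t)\le\varepsilon+2CK\,d(t_k)+\tfrac12d(t)+Cd(t)^2.
$$
If $\varepsilon$ is small in terms of $K$, continuity and induction on $k$ give $d\le1$. ∎

By the solution of (1.1) we mean the solution of (2.6) with $w=S(t)(u_0,u_1)$. By (2.4), it is continuous in $\mathcal H$ and depends continuously on the data. The same estimate shows that it scatters forward in time whenever $u\in L^3([0,\infty)\times\mathbb R^5)$.

## 3. Decomposition of the solution

### 3.1. Weighted linear estimates

**Lemma 3.1.** *We have*
$$
\big\||t|^{1/2}e^{it|\nabla|}\psi\big\|_{L^4_{t,x}}+\big\||t|^{1/4}e^{it|\nabla|}\psi\big\|_{L^2_tL^4_x}\lesssim\|\psi\|_{\dot B^{9/8}_{8/5,2}},\tag{3.1}
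$$
$$
\big\||t|^{-1/4}e^{it|\nabla|}\psi\big\|_{L^2_t\dot B^s_{8/3,2}}\lesssim\|\psi\|_{\dot H^{s+3/8}}.\tag{3.2}
$$

*Proof.* Both estimates are scale invariant. By (2.1) and Minkowski's inequality, the dyadic pieces can be summed in $\ell^2$. It therefore suffices to prove
$$
\||t|^{1/2}U\psi\|_{L^4_{t,x}}\lesssim\|\psi\|_{L^{8/5}},\qquad
\||t|^{1/4}U\psi\|_{L^2_tL^4_x}\lesssim\|\psi\|_{L^{8/5}},\qquad
\||t|^{-1/4}U\psi\|_{L^2_tL^{8/3}_x}\lesssim\|\psi\|_{L^2}.
$$

For the first bound, give spacetime the measure $t^{-6}dt\,dx$. By (2.2) and (2.3), the operator $\psi\mapsto t^2U(t)\psi$ maps $L^1$ to $L^\infty$ and $L^2$ to $L^3$. By the Riesz–Thorin theorem it maps $L^{8/5}$ to $L^4$, which is the claim.

For the second bound, normalize $\|\psi\|_{L^{8/5}}=1$. Bernstein's inequality handles $|t|\le1$. For dyadic $T\ge1$, split $\psi$ at the height $\lambda=T^{-5/4}$. Apply (2.2) with $r=4/3$ to the large part, and the endpoint $(q,r)=(2,4)$ of (2.3) to the small part:
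$$
\begin{aligned}
\||t|^{1/4}U\psi\|_{L^2_tL^4_x(T\le|t|\le2T)}
&\lesssim T^{-1/4}\|\psi1_{|\psi|>\lambda}\|_{L^{4/3}}+T^{1/4}\|\psi1_{|\psi|\le\lambda}\|_{L^2}\\
&=a_T^{3/4}+b_T^{1/2},
\end{aligned}
$$
where
$$
a_T=\lambda^{4/15}\int_{|\psi|>\lambda}|\psi|^{4/3}dx,\qquad b_T=\lambda^{-2/5}\int_{|\psi|\le\lambda}|\psi|^2dx.
$$
Summing the geometric series under the integrals gives $\sum_T(a_T+b_T)\lesssim\int|\psi|^{8/5}=1$. Hence $\sum_T(a_T^{3/2}+b_T)\lesssim1$, as required.

For the third bound, (2.2) gives $\|U(t)U(t')^*\|_{L^{8/5}\to L^{8/3}}\lesssim|t-t'|^{-1/2}$. By the $TT^*$ argument, it suffices that the kernel $|t|^{-1/4}|t-t'|^{-1/2}|t'|^{-1/4}$ defines a bounded operator on $L^2(\mathbb R)$. This follows from Schur's test with the function $|t|^{-1/2}$. ∎

### 3.2. The small part

On $[0,\infty)\times\mathbb R^5$ define
$$
\|f\|_Z=\|f\|_{L^3_{t,x}}+\|t^{1/2}f\|_{L^4_{t,x}}+\|t^{1/4}f\|_{L^2_tL^4_x}+\|t^{-1/4}f\|_{L^2_t\dot B^{1/8}_{8/3,2}}.
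$$

**Lemma 3.2.** *There is $\varepsilon_0>0$ such that, if $\|(f_0,f_1)\|_{\mathcal B}\le\varepsilon_0$, the solution $f$ of (1.1) with these data is global and $\|f\|_Z\lesssim\varepsilon_0$.*

*Proof.* Lemma 3.1, (2.1) and (2.4) give
$$
\|S(t)(f_0,f_1)\|_Z\le C\|(f_0,f_1)\|_{\mathcal B}.\tag{3.3}
$$
We claim that, for $t'>0$,
$$
\big\|1_{t>t'}S(t-t')(0,\psi)\big\|_Z\lesssim\|\psi\|_{\dot B^{1/8}_{8/5,2}}+(t')^{1/2}\|\psi\|_{L^2}.\tag{3.4}
$$
For the first and fourth terms of the norm, this follows from (3.3) and $t^{-1/4}\le(t-t')^{-1/4}$. For the two middle terms it follows from (3.3) on $t\ge2t'$, where $t\le2(t-t')$. On $[t',2t']$, Hölder's inequality in time bounds both middle terms by $C(t')^{1/2}\|S(t-t')(0,\psi)\|_{L^4_{t,x}}$, and (2.5) applies. This proves (3.4).

Integrate (3.4) in $t'$ and use Lemma 2.1:
$$
\begin{aligned}
\|\Box^{-1}F(f)\|_Z&\lesssim\|F(f)\|_{L^1_t\dot B^{1/8}_{8/5,2}}+\|t^{1/2}F(f)\|_{L^1_tL^2_x}\\
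&\lesssim\|t^{1/4}f\|_{L^2_tL^4_x}\|t^{-1/4}f\|_{L^2_t\dot B^{1/8}_{8/3,2}}+\|t^{1/4}f\|_{L^2_tL^4_x}^2\lesssim\|f\|_Z^2.
\end{aligned}
$$
For small $\varepsilon_0$, the map $f\mapsto S(t)(f_0,f_1)-\Box^{-1}F(f)$ therefore preserves the ball $\|f\|_Z\le2C\varepsilon_0$. This ball is complete in the $L^3_{t,x}$ metric by Fatou's lemma, and the map is a contraction in that metric by (2.7). ∎

### 3.3. The large part

Fix $(u_0,u_1)\in\mathcal B$ and write
$$
(u_0,u_1)=(f_0,f_1)+(z_0,z_1),
$$
where $\|(f_0,f_1)\|_{\mathcal B}\le\varepsilon_0$ and $z_0,z_1\in C_c^\infty$ are supported in $|x|\le R_0$. Let $f$ be the solution from Lemma 3.2. Then $z=u-f$ should satisfy
$$
z=S(t)(z_0,z_1)-\Box^{-1}\big(F(z+f)-F(f)\big).\tag{3.5}
$$

**Lemma 3.3.** *For some $t_0>0$, equation (3.5) has a solution on $[0,t_0]$, supported in $|x|\le R_0+t$, with $z\in L^4_{t,x}$ and $\partial z\in L^\infty_tL^2_x$.*

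*Proof.* Put $\|z\|_W=\|t^{-1/4}z\|_{L^2_tL^4_x([0,t_0]\times\mathbb R^5)}$. By (3.2) with $s=5/8$, (2.1) and Minkowski's inequality,
$$
\|v\|_W\lesssim\|\partial v(0)\|_{L^2}+\|\Box v\|_{L^1_tL^2_x}.
$$
By (1.4), with all norms taken over $[0,t_0]$,
$$
\|F(z+f)-F(z'+f)\|_{L^1_tL^2_x}\le\Big(t_0^{1/2}\big(\|z\|_W+\|z'\|_W\big)+2\|t^{1/4}f\|_{L^2_tL^4_x}\Big)\|z-z'\|_W.
$$
On a ball of fixed radius, the factor in parentheses tends to zero with $t_0$. The right side of (3.5) also preserves the support condition, because $F(z+f)-F(f)$ vanishes where $z$ does. The contraction principle gives a solution with $\Box z\in L^1_tL^2_x$, and (2.5) gives the stated bounds. ∎

Since its support is bounded, $z$ also lies in $L^2_{t,x}\cap L^3_{t,x}$. Thus $u=f+z$ on $[0,t_0]$.

## 4. Scattering and the uniform bound

Here we prove Theorem 1, assuming Proposition 1.2. All spacetime norms in this section are over $[0,\infty)\times\mathbb R^5$.

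### 4.1. Profile decomposition

Let $X=\dot B^{9/8}_{8/5,2}$ and $Y=\dot B^{1/2}_{2,3}$, as spaces of complex-valued functions.

**Theorem 2** (Bahouri–Cohen–Koch [2, Theorem 1.1]). *Let $(\psi_n)$ be bounded in $X$. Along a subsequence there are $\psi^j\in X$, $\lambda_n^j>0$ and $x_n^j\in\mathbb R^5$ such that*
$$
\psi_n=\sum_{j=1}^J(\lambda_n^j)^2\psi^j\big(\lambda_n^j(\cdot-x_n^j)\big)+r_n^J,\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_Y=0,
$$
*and, for $j\ne k$,*
$$
|\log(\lambda_n^j/\lambda_n^k)|+\lambda_n^j|x_n^j-x_n^k|\to\infty.\tag{4.1}
$$

The theorem in [2] makes two assumptions on the pair $X\subset Y$. One is a Fatou property, verified there for Besov spaces. The other is that deleting the $m$ largest wavelet terms leaves a remainder that tends to zero in $Y$ as $m\to\infty$, uniformly on the unit ball of $X$.

To check the latter, recall that the norms of $X$ and $Y$ are equivalent to the $\ell^2\ell^{8/5}$ and $\ell^3\ell^2$ norms of the normalized wavelet coefficients $d$. The $m$-th largest coefficient is at most $m^{-1/2}\|d\|_{\ell^2\ell^{8/5}}$. The assumption then follows from
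$$
\|d\|_{\ell^3\ell^2}\le\|d\|_{\ell^{5/2}\ell^2}\le\|d\|_{\ell^\infty}^{1/5}\|d\|_{\ell^2\ell^{8/5}}^{4/5}.
$$

The remainders are controlled by a standard refinement of the Strichartz inequality.

**Lemma 4.1.** $\|e^{it|\nabla|}\psi\|_{L^3_{t,x}}\lesssim\|\psi\|_Y$.

*Proof.* Let $w_j=e^{it|\nabla|}P_j\psi$ and $c_j=2^{j/2}\|P_j\psi\|_{L^2}$. For $j\le k$, (2.3) gives
$$
\|w_jw_k\|_{L^{3/2}_{t,x}}\le\|w_j\|_{L^{12/5}_tL^{24/7}_x}\|w_k\|_{L^4_tL^{8/3}_x}\lesssim2^{-(k-j)/8}c_jc_k.
$$
By the square function estimate and $\ell^{3/2}\subset\ell^2$,
$$
\Big\|\sum_jw_j\Big\|_{L^3}^3\lesssim\iint\Big(\sum_j|w_j|^{3/2}\Big)^2\lesssim\sum_{j,k}2^{-3|j-k|/16}(c_jc_k)^{3/2}\lesssim\sum_jc_j^3.\qquad∎
$$

### 4.2. Proof of Theorem 1

Global existence and (1.2) follow from Proposition 1.2 and time reversal. If (1.3) fails, there is a bounded sequence $(u_0^n,u_1^n)$ in $\mathcal B$ whose solutions satisfy $\|u_n\|_{L^3}\to\infty$.

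Apply Theorem 2 to $\psi_n=u_0^n-i|\nabla|^{-1}u_1^n$. The free wave with data $(u_0^n,u_1^n)$ is $w_n=\operatorname{Re}e^{it|\nabla|}\psi_n$. Put $w^j=\operatorname{Re}e^{it|\nabla|}\psi^j$ and
$$
D_n^jh(t,x)=(\lambda_n^j)^2h\big(\lambda_n^jt,\lambda_n^j(x-x_n^j)\big).
$$
By Lemma 4.1,
$$
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|w_n-\sum_{j\le J}D_n^jw^j\Big\|_{L^3}=0.\tag{4.2}
$$

For $j\ne k$, (4.1) implies $\|D_n^jh\cdot D_n^kh'\|_{L^{3/2}}\to0$. This is immediate for bounded compactly supported $h,h'$, and extends to $h,h'\in L^3$ by density. Consequently, for any $h^1,\dots,h^J\in L^3$,
$$
\Big\|\sum_jD_n^jh^j\Big\|_{L^3}^3\to\sum_j\|h^j\|_{L^3}^3,\qquad
\Big\|F\Big(\sum_jD_n^jh^j\Big)-\sum_jF(D_n^jh^j)\Big\|_{L^{3/2}}\to0.\tag{4.3}
$$
Since $w_n$ is bounded in $L^3$, (4.2) and (4.3) give $\sum_j\|w^j\|_{L^3}^3<\infty$.

Let $u^j$ solve (1.1) with the data of $w^j$, which belong to $\mathcal B$. Each $u^j$ is in $L^3$ by Proposition 1.2, and $\|u^j\|_{L^3}\le2\|w^j\|_{L^3}$ for large $j$ by Lemma 2.2(a). Hence
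$$
K=1+\Big(\sum_j\|u^j\|_{L^3}^3\Big)^{1/3}<\infty.
$$
The function $v=\sum_{j\le J}D_n^ju^j$ satisfies
$$
v-w_n+\Box^{-1}F(v)=\Big(\sum_{j\le J}D_n^jw^j-w_n\Big)+\Box^{-1}\Big(F(v)-\sum_{j\le J}F(D_n^ju^j)\Big).
$$
Fix $J$ large. By (4.2), (4.3) and (2.4), for all large $n$ the right side has $L^3$ norm at most $\varepsilon(K)$, and $\|v\|_{L^3}\le K$. Lemma 2.2(b) gives $\|u_n\|_{L^3}\le K+1$, a contradiction. ∎

## 5. Null coordinates and spacetime estimates

### 5.1. Reduction of Proposition 1.2

Let $f,z,t_0,R_0$ be as in Section 3.3. Choose a smooth function $\eta(t)$ with $\eta=0$ for $t\le t_0/3$ and $\eta=1$ for $t\ge2t_0/3$. On $[0,t_0]$, the function $\eta z$ solves
$$
\Box\zeta+F(\zeta+f)-F(f)=g\tag{5.1}
$$
with zero data, where
$$
g=\eta''z+2\eta'\partial_tz+F(\eta z+f)-F(f)-\eta\big(F(z+f)-F(f)\big).
$$
The function $g$ vanishes outside $t_0/3\le t\le2t_0/3$, and we extend it by zero. Its support is a compact subset of
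$$
\Gamma=\{(t,x):t\ge t_0/3,\ |x|\le R_0+t\}.
$$
Since $|g|\lesssim|z|+|\partial_tz|+|z|^2+|z||f|$, Lemmas 3.2 and 3.3 give $g\in L^2_{t,x}$.

It suffices to find a distributional solution $\zeta\in L^3_{t,x}$ of (5.1) on $\{t>0\}$ that is supported in $\Gamma$. To see this, note that such a $\zeta$ satisfies the Duhamel form of (5.1), by uniqueness for the linear wave equation. Then $\zeta+f$ and $\eta z+f$ solve the same equation of the form (2.6), so $\zeta=\eta z$ on $[0,t_0]$. The function
$$
u=f+\zeta+(1-\eta)z
$$
equals $f+z$ on $[0,t_0]$, and equals $f+\zeta$ for $t>2t_0/3$, where $g=0$. It is therefore a solution of (1.1) in $L^3([0,\infty)\times\mathbb R^5)$.

The construction of $\zeta$ rests on the following a priori estimate.

**Proposition 5.1.** *Let $I=[t_1,t_2]$. Suppose that $(v,\partial_tv)\in C(I;H^1\times L^2)$, that $v$ has bounded support, and that $\Box v\in L^1_tL^2_x$. Put*
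$$
\Lambda=E(v(t_1))^{1/2}+\|\Box v+F(v)\|_{L^1_tL^2_x(I\times\mathbb R^5)}.
$$
*Then, with an absolute constant $C$,*
$$
\sup_{t\in I}E(v(t))^{1/2}\le\Lambda,\qquad\|v\|_{L^4(I\times\mathbb R^5)}\le C\Lambda.
$$

### 5.2. An interaction Morawetz inequality

Let $\phi\in C_c^\infty(\mathbb R^{1+5})$ be real and let $\chi=1_I(t)$. Define
$$
N=\Box\phi+\chi F(\phi),\qquad
\mathcal E=\|\partial\phi\|_{L^\infty_tL^2_x}^2+\sup_{t\in I}\|\phi(t)\|_{L^3}^3+\|N\|_{L^1_tL^2_x}^2.
$$
We use the orthogonal coordinates
$$
s=\frac{t+x_5}{\sqrt2},\qquad\tau=\frac{t-x_5}{\sqrt2},\qquad y=(x_1,\dots,x_4).
$$
In this subsection $\nabla$, $\operatorname{div}$ and $\Delta$ act in $y$, and repeated indices are summed from $1$ to $4$. The equation reads
$$
2\phi_{s\tau}=\Delta\phi-\chi F(\phi)+N,\tag{5.2}
$$
and $\chi$ does not depend on $y$. Integrating along null lines, define the following functions of $(\tau,y)$:
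$$
m=\int\phi^2\,ds,\qquad\rho=\int\phi_s^2\,ds,\qquad p=-\int\phi_s\nabla\phi\,ds.
$$

**Lemma 5.2.**
$$
\int_{\mathbb R}\iint_{\mathbb R^4\times\mathbb R^4}\frac{m(\tau,y)\,\rho(\tau,y')}{|y-y'|^3}\,dy\,dy'\,d\tau\lesssim\mathcal E^2.
$$

*Proof.* **Step 1: flux bounds.** Put $V=|\phi|^3/3$. Multiplying (5.2) by $\phi_s$ and by $\phi_\tau$ gives
$$
\partial_\tau(\phi_s^2)+\partial_s\big(\tfrac12|\nabla\phi|^2+\chi V\big)-\operatorname{div}(\phi_s\nabla\phi)=N\phi_s+V\partial_s\chi,
$$
$$
\partial_\tau\big(\tfrac12|\nabla\phi|^2+\chi V\big)+\partial_s(\phi_\tau^2)-\operatorname{div}(\phi_\tau\nabla\phi)=N\phi_\tau+V\partial_\tau\chi.
$$
Here $\partial_s\chi=\partial_\tau\chi=2^{-1/2}(\delta(t-t_1)-\delta(t-t_2))$. So both right sides are measures of total mass $O(\mathcal E)$. Integrating over half-spaces $\{\tau\le\tau_0\}$ gives $\sup_\tau\iint(\phi_s^2+|\nabla\phi|^2)\,ds\,dy\lesssim\mathcal E$. Therefore
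$$
\sup_\tau\big(\|\rho(\tau)\|_{L^1_y}+\|p(\tau)\|_{L^1_y}\big)\lesssim\mathcal E.\tag{5.3}
$$

**Step 2: balance laws.** Integrating the first identity in $s$ gives
$$
\partial_\tau\rho+\operatorname{div}p=\alpha,\qquad\|\alpha\|_{L^1_{\tau,y}}\lesssim\mathcal E.\tag{5.4}
$$
An integration by parts in $s$ gives
$$
\partial_\tau p=-2\int\phi_{s\tau}\nabla\phi\,ds+\nabla\int\phi\,\phi_{s\tau}\,ds.
$$
Insert (5.2) and use the identities
$$
-\phi_j\Delta\phi+\tfrac12\partial_j(\phi\Delta\phi)=-\partial_k(\phi_j\phi_k)+\tfrac14\partial_j\Delta(\phi^2),
$$
$$
\phi_jF(\phi)-\tfrac12\partial_j(\phi F(\phi))=-\tfrac16\partial_j|\phi|^3.
$$
The result is
$$
\partial_\tau p_j=-\partial_k\sigma_{jk}+\partial_j\big(\tfrac14\Delta m-\Pi+\tfrac12\gamma\big)+\beta_j,\tag{5.5}
$$
where
$$
\sigma_{jk}=\int\phi_j\phi_k\,ds,\quad\Pi=\frac16\int\chi|\phi|^3ds,\quad\gamma=\int\phi N\,ds,\quad\beta=-\int N\nabla\phi\,ds.
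$$
Note that $\Pi\ge0$ and $\|\beta\|_{L^1_{\tau,y}}\lesssim\mathcal E$.

**Step 3: the Morawetz action.** Let $a(y)=|y|$. On $\mathbb R^4$, its Hessian $(a_{jk})$ is nonnegative, $\Delta a=3/|y|$ and $\Delta^2a=-3/|y|^3$, all in the sense of distributions. Define
$$
M(\tau)=\iint a_j(y-y')\,p_j(\tau,y)\,\rho(\tau,y')\,dy\,dy'.
$$
Let a prime denote evaluation at the primed variables. By (5.4) and (5.5),
$$
\begin{aligned}
\frac{dM}{d\tau}={}&\iint a_{jk}\,(\sigma_{jk}\rho'-p_jp_k')+3\iint\frac{\Pi\rho'}{|y-y'|}+\frac34\iint\frac{m\rho'}{|y-y'|^3}\\
&+\iint a_j\,(\beta_j\rho'+p_j\alpha')-\frac32\iint\frac{\gamma\rho'}{|y-y'|}.
\end{aligned}\tag{5.6}
$$
After symmetrizing in $y$ and $y'$, the first term equals
$$
\frac12\int a_{jk}(y-y')\,\Omega_j\Omega_k\,ds\,ds'\,dy\,dy',\qquad\Omega=\phi_s'\nabla\phi-\phi_s(\nabla\phi)'.
$$
It is therefore nonnegative, and so is the second term. Since $M$ has compact support, it remains to bound the $\tau$-integrals of the last two terms by $C\mathcal E^2$.

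For the fourth term, this follows from $|\nabla a|\le1$, (5.3), and the $L^1$ bounds on $\alpha$ and $\beta$.

For the fifth, put $\Phi(\tau,y)=\int\rho(\tau,y')|y-y'|^{-1}dy'$. Fix $(t,x_5)$, and hence $\tau$. Minkowski's inequality, Hardy's inequality in $\mathbb R^4$ and (5.3) give
$$
\|\phi\Phi\|_{L^2_y}\le\|\rho(\tau)\|_{L^1}\sup_{y'}\Big\|\frac{\phi}{|y-y'|}\Big\|_{L^2_y}\lesssim\mathcal E\|\nabla\phi\|_{L^2_y}.
$$
Squaring and integrating in $x_5$, we obtain $\|\phi\Phi\|_{L^\infty_tL^2_x}\lesssim\mathcal E^{3/2}$. Thus the fifth term contributes at most $C\iint|N||\phi|\Phi\,dt\,dx\lesssim\mathcal E^2$. ∎

### 5.3. The $L^4$ estimate

**Lemma 5.3.** *With $\phi$ and $\mathcal E$ as above, $\|\phi\|_{L^4(\mathbb R^{1+5})}^4\lesssim\mathcal E^2$.*

*Proof.* Consider the ten null vectors $\ell=(1,\pm e_i)/\sqrt2$. Every $\xi\in\mathbb R^6$ satisfies $\max_\ell|\ell\cdot\xi|\ge|\xi|/\sqrt{10}$. Choose a smooth partition of unity $1=\sum_\ell\mu_\ell(\xi)$ on $\mathbb R^6\setminus\{0\}$, homogeneous of degree zero, with $\mu_\ell$ supported where $|\ell\cdot\xi|\ge|\xi|/4$. Since $\mathcal E$ is invariant under spatial rotations, it is enough to estimate $\mu_\ell(D)\phi$ for $\ell=(1,e_5)/\sqrt2$.

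In this case $\ell\cdot\xi$ is the frequency dual to $s$. Let
$$
\phi^j=P^{(s)}_jP^{(y)}_{\le j+3}\phi,
$$
where the superscripts on $P$ indicate the variables in which the projections act. The support condition gives $\mu_\ell(D)\phi=\mu_\ell(D)\sum_j\phi^j$. By Mikhlin's theorem and the square function estimate in $s$,
$$
\|\mu_\ell(D)\phi\|_{L^4}^4\lesssim\sum_{k\le j}\int|\phi^j|^2|\phi^k|^2\,ds\,dy\,d\tau.\tag{5.7}
$$

Fix $\tau$, and put
$$
b_j(y)=\|P_j^{(s)}\phi(\cdot,\tau,y)\|_{L^2_s}^2,\qquad\kappa_j(y)=2^{4j}(1+2^j|y|)^{-5}.
$$
The kernel of $P^{(y)}_{\le j+3}$ is $O(\kappa_j)$. Hence the Minkowski, Cauchy–Schwarz and Bernstein inequalities give
$$
\|\phi^j\|_{L^2_s}^2\lesssim\kappa_j*b_j,\qquad\|\phi^k\|_{L^\infty_s}^2\lesssim2^k\,\kappa_k*b_k.
$$
For $k\le j$ we have $\kappa_j*\kappa_k\lesssim\kappa_k\le2^k|y|^{-3}$, so
$$
\iint|\phi^j|^2|\phi^k|^2\,ds\,dy\lesssim2^{2k}\iint\frac{b_k(y)\,b_j(y')}{|y-y'|^3}\,dy\,dy'.
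$$
Bound $2^{2k}$ by $2^{2j}$. Plancherel's theorem gives $\sum_kb_k\lesssim m$ and $\sum_j2^{2j}b_j\lesssim\rho$. So the right side of (5.7) is $O(\mathcal E^2)$ by Lemma 5.2. ∎

*Proof of Proposition 5.1.* By (2.5), $v\in L^4_{t,x}$, so $F(v)\in L^1_tL^2_x$. The energy identity
$$
\frac{d}{dt}E(v)=\int\big(\Box v+F(v)\big)\partial_tv\,dx
$$
therefore holds, and it gives the first bound.

For the second, extend $v$ outside $I$ as a free wave. Then $\|\partial v(t)\|_{L^2}\lesssim\Lambda$ for all $t$. Choose $R$ so large that $I\subset[-R,R]$ and $v$ is supported in $|x|\le R+|t|$. By Poincaré's inequality, $\|v(t)\|_{L^2}\lesssim R\Lambda$ for $|t|\le2R$.

Take $\theta\in C_c^\infty(-2,2)$ equal to one on $[-1,1]$, and set $\phi=\theta(t/R)v$. Then
$$
\Box\phi+1_IF(\phi)=1_I\big(\Box v+F(v)\big)+R^{-2}\theta''(t/R)\,v+2R^{-1}\theta'(t/R)\,\partial_tv.
$$
Hence the quantity $\mathcal E$ associated with $\phi$ is $O(\Lambda^2)$, uniformly in $R$.

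Finally, mollify $\phi$ in spacetime to obtain $\phi_\epsilon\in C_c^\infty$. We have $\phi_\epsilon\to\phi$ in $C_tH^1\cap C^1_tL^2\cap L^4_{t,x}$ and $\Box\phi_\epsilon\to\Box\phi$ in $L^1_tL^2_x$. Since $H^1\subset L^3$ and $I$ is bounded, the corresponding quantities $\mathcal E$ converge. Lemma 5.3 gives $\|\phi\|_{L^4}\lesssim\Lambda$. ∎

### 5.4. Inversion and the proof of Proposition 1.2

We now construct the function $\zeta$ required in Section 5.1. Constants in this subsection may depend on the data.

Replace $t$ by $t+R_0+1$. Then $\Gamma\subset\{t-|x|\ge1\}$, and the old and new times are comparable on $\Gamma$. By Lemma 3.2, the function $h=f1_\Gamma$ satisfies $t^{1/2}h\in L^4_{t,x}$.

Put $\omega=t^2-|x|^2$. The inversion
$$
(T,X)=\iota(t,x)=\omega^{-1}(-t,x)
$$
maps $C_+=\{t>|x|\}$ conformally onto $C_-=\{T<-|X|\}$. It preserves the causal order, has Jacobian $\omega^{-6}$, and maps $\Gamma$ into $\{-1\le T<0\}$. For a function $\psi$ on $C_+$, define $\tilde\psi$ on $C_-$ by $\tilde\psi\circ\iota=\omega^2\psi$. Kelvin's identity and a change of variables give
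$$
(\Box\tilde\psi)\circ\iota=\omega^4\,\Box\psi,\qquad\|\tilde\psi\|_{L^3}=\|\psi\|_{L^3},\qquad\big\||T|^{1/2}\tilde\psi\big\|_{L^4}=\|t^{1/2}\psi\|_{L^4}.\tag{5.8}
$$

Define $g^*$ by $g^*\circ\iota=\omega^4g$, and extend $\tilde h$ and $g^*$ by zero outside $C_-$. Then $|T|^{1/2}\tilde h\in L^4$, and $g^*\in L^2$ has compact support in $C_-$. Consider the problem
$$
\Box v+F(v+\tilde h)-F(\tilde h)=g^*\quad\text{on }[-1,0)\times\mathbb R^5,\qquad(v,\partial_Tv)|_{T=-1}=0.\tag{5.9}
$$

**Local existence.** On an interval $I\subset[-1,-\delta]$, (1.4) gives
$$
\|F(v+\tilde h)-F(v'+\tilde h)\|_{L^1L^2}\le|I|^{1/2}\big(\|v\|_{L^4}+\|v'\|_{L^4}+2\|\tilde h\|_{L^4}\big)\|v-v'\|_{L^4}.
$$
By (2.5), equation (5.9) is locally solvable in $\dot H^1\times L^2$ by contraction in $L^4$. For fixed $\delta$, the length of the existence interval depends only on the energy norm of the initial state. All iterates vanish outside the causal future of $\operatorname{supp}g^*$. So the same holds for $v$, and Proposition 5.1 applies to $v$.

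**Energy growth.** Let $e(T)=E(v(T))^{1/2}$. For an interval $I=[T_1,T_2]$ on which $v$ exists, put
$$
c(I)=\|\tilde h\|_{L^{4/3}_TL^4_X(I\times\mathbb R^5)}\le|I|^{1/2}\|\tilde h\|_{L^4(I\times\mathbb R^5)}.
$$
By (1.4), on $I$,
$$
\|\Box v+F(v)\|_{L^1L^2}\le\|g^*\|_{L^1L^2}+2c(I)\|v\|_{L^4}.
$$
Suppose that $c(I)$ is below a small absolute constant. The second bound of Proposition 5.1 then gives $\|v\|_{L^4}\le C\big(e(T_1)+\|g^*\|_{L^1L^2}\big)$. Inserting this in the first bound, we obtain
$$
\sup_{T\in I}e(T)\le\big(1+Cc(I)\big)\Big(e(T_1)+\|g^*\|_{L^1L^2(I\times\mathbb R^5)}\Big).\tag{5.10}
$$
Each $[-1,-\delta]$ is a finite union of intervals with $c(I)$ small. The energy therefore stays bounded there, and $v$ exists on all of $[-1,0)$.

Now let $I_k=[-2^{-k},-2^{-k-1}]$. Since $|I_k|\le|T|$ on $I_k$,
$$
c(I_k)\le\big\||T|^{1/2}\tilde h\big\|_{L^4(I_k\times\mathbb R^5)}\longrightarrow0.
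$$
For large $k$, we thus have $1+Cc(I_k)\le2^{1/4}$, and $g^*=0$ on $I_k$. Iterating (5.10) gives $\sup_{I_k}E(v)\lesssim2^{k/2}$. Hence
$$
\int_{-1}^0\int_{\mathbb R^5}|v|^3\,dX\,dT\le3\sum_{k\ge0}|I_k|\sup_{I_k}E(v)\lesssim\sum_{k\ge0}2^{-k/2}<\infty.
$$

**Return to the original coordinates.** Extend $v$ by zero to $T<-1$. Set $\zeta=\omega^{-2}\,v\circ\iota$ on $C_+$ and $\zeta=0$ elsewhere. Because $\iota$ preserves the causal order, $\zeta$ is supported in the causal future of $\operatorname{supp}g$, which lies in $\Gamma$. By (5.8) and the homogeneity of $F$, we have $\zeta\in L^3_{t,x}$ and
$$
\Box\zeta+F(\zeta+h)-F(h)=g.
$$
Since $h=f$ on $\Gamma$ and $\zeta=0$ off $\Gamma$, this is (5.1). Undoing the time translation completes the proof of Proposition 1.2, and with it the proof of Theorem 1. ∎
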